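\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sP}{\mathsf{P}}

\title[The smooth Lichnerowicz conjecture in dimension three]{The Lorentzian Lichnerowicz conjecture for smooth three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

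\begin{document}
\begin{abstract}
We prove that a closed smooth Lorentzian three-manifold with essential conformal group is conformally flat. This settles the Lorentzian Lichnerowicz conjecture in dimension three, assuming neither analyticity of the metric nor connectedness of the group. More precisely, if the conformal group is non-compact and the Cotton tensor is not identically zero, then the conformal class contains an invariant, locally homogeneous metric. As applications, we identify these non-flat geometries, show that the conformal group is compact whenever the fundamental group is finite, and show that non-flat germs with higher-order fixed points cannot be realized on closed three-manifolds.
\end{abstract}

\maketitle

\section{Introduction}
A closed manifold with enough symmetry ought to be recognizable from that symmetry alone. Call a group of conformal transformations \emph{essential} if it preserves no metric in the conformal class. Ferrand \cite{Ferrand} and Obata \cite{Obata} proved that the round sphere is the only closed Riemannian manifold with essential conformal group. In Lorentzian signature there are infinitely many topological types \cite{Fr05}, but every known example is conformally flat. The \emph{Lorentzian Lichnerowicz conjecture}, which goes back to a question of D'Ambra and Gromov \cite{DG}, asserts that this is always so in dimension at least three. Its analogue fails in all higher signatures \cite{Fr15}.

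The existing results assume either analyticity or a large supply of symmetries. Frances and Melnick \cite{FM} proved the conjecture for real-analytic three-manifolds when the identity component of the conformal group is essential. Melnick and Pecastaing \cite{MP} proved it for real-analytic manifolds with finite fundamental group, and \cite{DFMPZ} gives a local version for analytic conformal vector fields. For smooth metrics, it is known in the presence of an essential non-compact simple group \cite{Pec}, and in locally homogeneous settings \cite{Meh,LMZ}.

Analyticity matters because conformal dynamics tends to produce flatness only on an open set, and in the smooth category flatness need not spread. Frances \cite{Fr07} found smooth germs with higher-order fixed points that are flat on one open set and curved on another. Using his sprawl construction, Erickson \cite{Erickson} turned such local automorphisms into global automorphisms of open manifolds. Whatever excludes this behavior on a closed manifold must therefore be global. In this paper we find the global obstructions in dimension three.

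\begin{theorem}\label{llc}
A closed connected smooth Lorentzian three-manifold with essential conformal group is conformally flat.
\end{theorem}

A compact group preserves a metric in the conformal class, by averaging, so Theorem \ref{llc} follows from our main result.

\begin{theorem}\label{main}
Let $(M,g)$ be a closed connected smooth Lorentzian three-manifold that is not conformally flat. If $\Conf(M,g)$ is non-compact, then the Cotton tensor vanishes nowhere, and $[g]$ contains a locally homogeneous metric invariant under $\Conf(M,g)$.
\end{theorem}

We make no claim about higher dimensions.

Rather than trying to spread flatness, we work where the Cotton tensor is non-zero. The hard case is when it is nilpotent, so that it singles out a flow by null geodesics. Away from certain homogeneous geometries, we show that the orbits of this flow can neither recur nor escape. Recurrence would produce invariant tori, whose helicity is incompatible with the way the group collapses their volume. Escape would force $M$ to have infinite volume.

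Several ingredients have earlier sources. Following a sequence of transformations along the curves it contracts is the method of approximate stability of Zeghib \cite{Zeghib} and Frances \cite{Fr12}, used also in \cite{FM,MP}. The first-singular-point argument in Lemma \ref{complete} is in the spirit of Carri\`ere \cite{Carriere}, and its last step is a case of a theorem in \cite{Fr12}. Bounding helicity by energy is an idea of Arnold \cite{Arnold}; for the exponent $3/2$, see Freedman and He \cite{FH}.

\section{Preliminaries}
We use \cite{CS} as our reference for conformal Cartan geometries and Weyl connections, and only fix notation here.

For the rest of the proof, $(M,g)$ satisfies the hypotheses of Theorem \ref{main}. The invariant metrics we construct do not depend on orientations. We may therefore pass to a finite cover and assume that $M$ is oriented and time-oriented. Let $\Gamma$ be the non-compact group of conformal transformations preserving both orientations. Lengths, norms $\|\cdot\|$ and volumes refer to a fixed Riemannian metric. The symbols $\lesssim$ and $\approx$ hide constants that depend only on $M$ and on compact sets fixed in advance, and $\delta>0$ is a small constant of the same kind.

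\subsection{Frames and weights}
Let $(\sG,\omega)$ be the normal Cartan geometry of type $(G,P)$ over $M$, where $G=\mathrm{SO}^0(2,3)$ and $P$ is the stabilizer of a null ray $o$. The group $\Gamma$ acts properly on $\sG$ \cite[Theorem I.3.2]{Kob}. Write $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$. Choose a basis $e_u,e_x,e_v$ of $\mathfrak g_{-1}$ whose only non-zero products are $\langle e_u,e_v\rangle=\langle e_x,e_x\rangle=1$, and let $\xi_u,\xi_x,\xi_v$ be the dual basis of $\mathfrak g_1$. Then $\mathfrak g_0=\mathfrak a\oplus\R n\oplus\R\bar n$, where $\mathfrak a$ is diagonal and $n,\bar n$ generate the null rotations fixing $e_v,e_u$ respectively.

A \emph{frame} $\phi\in\sG$ over $y$ consists of a conformal basis $(E_u,E_x,E_v)$ of $T_yM$, with dual basis $(\theta^u,\theta^x,\theta^v)$, and the value at $y$ of a Weyl connection. An element $\Upsilon\in\mathfrak g_1$ adds
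\begin{equation}\label{weyl}
\Upsilon(A)A'+\Upsilon(A')A-\langle A,A'\rangle\Upsilon^\sharp
\end{equation}
to $\nabla_AA'$. We regard each $Z\in\mathfrak g$ as the vector field $\omega^{-1}(Z)$. These fields commute as in $\mathfrak g$, up to a $\mathfrak g_1$-valued curvature term given by the Cotton tensor $C=d^\nabla\sP$, where $\sP$ is the Schouten tensor. Along the flow of an element of $\mathfrak g_{-1}$, the basis is parallel and $\sP$ vanishes on the direction of motion.

\begin{definition}
A function on a bundle of frames has \emph{weight} $\tau^k\rho^l$ if replacing the basis by $(\tau E_u,\rho E_x,\rho^2\tau^{-1}E_v)$ multiplies it by $\tau^k\rho^l$. It is a \emph{relative invariant} if it is also invariant under the unipotent radical of the structure group of that bundle.
\end{definition}

By \eqref{weyl}, up to a common sign,
\begin{equation}\label{coroots}
[\xi_v,e_v],\quad[\xi_x,e_x],\quad[\xi_u,e_u]\quad\text{act by}\quad l,\quad k+l,\quad 2k+l
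\end{equation}
on functions of weight $\tau^k\rho^l$.

The Cotton--York tensor $Y=*C$ is symmetric, trace-free and divergence-free. Its components
\[
\begin{gathered}
c_2=Y(E_u,E_u),\qquad c_1=Y(E_u,E_x),\qquad c_0=Y(E_x,E_x),\\
c_{-1}=Y(E_x,E_v),\qquad c_{-2}=Y(E_v,E_v)
\end{gathered}
\]
have weights $\tau^i\rho^{3-i}$. Up to sign, $C(E_u,E_x,\cdot)$, $C(E_v,E_u,\cdot)$ and $C(E_x,E_v,\cdot)$ equal $Y(E_u,\cdot)$, $Y(E_x,\cdot)$ and $Y(E_v,\cdot)$. By the \emph{curvature jets} we mean the iterated derivatives of the $c_i$ along $\mathfrak g$.

We will use development in the following form. Suppose that $f\in\Gamma$ and $f\phi=\phi'p$, with $p\in P$ and $\phi'$ in a fixed compact set. Let $\gamma$ be a path in $G$ starting at the identity, such that $p\gamma o$ has length less than $\delta$ in $G/P$. Write $p\gamma(t)=\gamma'(t)p(t)$, with $\gamma'$ a short path starting at the identity and $p(t)\in P$. Then $\gamma'$ is the development of a path $\phi'(t)$ starting at $\phi'$. Hence $\gamma$ is the development of a path $\phi(t)$ starting at $\phi$, namely the one with
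\begin{equation}\label{dev}
f\phi(t)=\phi'(t)p(t).
\end{equation}

\subsection{Framed sets}
We call an object \emph{natural} if it is determined by the local oriented, time-oriented conformal structure. Natural objects are $\Gamma$-invariant.

\begin{definition}
A non-empty open set is \emph{framed} if it lies in a $\Gamma$-invariant open set over which $\sG$ has a $\Gamma$-invariant reduction to a compact group.
\end{definition}

For instance, a natural conformal basis of vector fields makes a set framed, because it determines a metric and hence a Weyl connection.

\begin{lemma}\label{collapse}
If $K$ is a compact subset of a framed set, then $\vol(fK)\to0$ as $f\to\infty$ in $\Gamma$. In particular, an invariant open set carrying an invariant metric $h$ with $\vol_h\lesssim\vol$ contains no framed set.
\end{lemma}
\begin{proof}
The group acts properly on the reduction, hence on the invariant open set $W$ beneath it. So $fK$ eventually leaves each compact subset of $W$, and these subsets exhaust the finite volume of $W$. The second statement follows because $\vol_h(fK)$ is constant.
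\end{proof}

\section{The local alternatives}
In this section we dispose of non-nilpotent Cotton tensors, and then describe the nilpotent ones on a dense open set.

\subsection{Non-nilpotent Cotton tensors}
Suppose that a metric $h$ has a vector field $Z$, of constant length, such that
\begin{equation}\label{homog}
\nabla_AZ=b\,A\times Z,\qquad \sP=\lambda_1h+\lambda_2Z^\flat\otimes Z^\flat
\end{equation}
for constants $b,\lambda_1,\lambda_2$. Then $Z$ is a Killing field. The connection $\nabla_A-bA\times$ preserves $h$ and $Z$, so it has parallel torsion and curvature. Thus $h$ is locally homogeneous.

\begin{proposition}\label{nonnil}
If the endomorphism $Y$ is not nilpotent at some point, then the conclusion of Theorem \ref{main} holds.
\end{proposition}
\begin{proof}
Put $I=(\tr Y^2)^6+(\tr Y^3)^4$. On $V=\{I>0\}$, the metric $h=I^{1/18}g$ is natural and $\vol_h\lesssim\vol$. So $V$ contains no framed set.

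On an open set where the Jordan type of $Y$ is constant, $Y$ reduces the $h$-orthonormal frames to its stabilizer in $\mathrm O(1,2)$. This stabilizer is compact unless $Y=\lambda(Z^\flat\otimes Z^\flat-\frac13h)$ with $Z$ a unit spacelike vector. By density, $Y$ has this form throughout $V$, and $\lambda$ is locally constant by the choice of $h$.

Every natural tensor must now be invariant under the boosts of $Z^\perp$, since a non-zero component of non-zero boost weight could be normalized to give a framed set. Thus $\nabla_AZ=aA^\perp+bA\times Z$, the tensor $\sP$ has the form in \eqref{homog}, and $db,d\lambda_1,d\lambda_2$ are multiples of $Z^\flat$. From $\operatorname{div}Y=0$ we get $a=0$. Hence $Z$ is Killing, and $b,\lambda_1,\lambda_2$ are locally constant. So \eqref{homog} holds.

The $2$-jet of a conformal vector field satisfies a linear differential equation along any path. Therefore $g(Z,Z)=I^{-1/18}$ stays bounded along paths of finite length in $V$, and $V=M$.
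\end{proof}

\subsection{Generators}
From now on, $Y$ is nilpotent everywhere. If $Y^2\not\equiv0$, put $j=1$ and $U=\{Y^2\neq0\}$. Otherwise put $j=2$ and $U=\{Y\ne0\}$. On $U$, the kernel of $Y$ contains a unique null line $\ell$. In frames with $E_v\in\ell$ we have $c_i=0$ for $i<j$, and $c:=c_j\neq0$.

For such frames, extend $E_v$ to a section of $\ell$ and put $\mu(A)=\theta^x(\nabla_AE_v)$. The equation $\operatorname{div}Y=0$ gives
\[
\mu(E_v)=0,\qquad e_vc=-(3-j)\mu(E_x)c.
\]
So, as in the Goldberg--Sachs theorem, $\ell$ is geodesic and $\ell^\perp$ is integrable. We call the integral curves of $\ell$ \emph{generators}, and the integral surfaces of $\ell^\perp$ \emph{leaves}. The Raychaudhuri equation reads $e_v\mu(E_x)=-\mu(E_x)^2$. Along the flow of $e_v$, with $\mu_0$ the initial value of $\mu(E_x)$, we therefore have
\begin{equation}\label{pole}
c(v)=c(0)(1+\mu_0v)^{j-3}.
\end{equation}

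By \eqref{weyl}, the conditions $E_v\in\ell$ and $\mu(E_x)=0$ define a principal subbundle $\sB$ over $U$. Its structure group $B$ has Lie algebra $\mathfrak a\oplus\langle n,\xi_x,\xi_u\rangle$. The field $e_v$ is tangent to $\sB$, and its flow preserves $c$ and $\theta^u\wedge\theta^x$. Since $\Ad(B)e_v\subset\R e_v+\R n$, the flow parameter $v$ on a generator is well defined up to affine changes. A generator is \emph{complete} if $v$ ranges over all of $\R$.

For $\phi\in\sB$, define its \emph{sizes}
\[
\rho=g(E_x,E_x)^{1/2},\qquad\nu=\|E_v\|,\qquad\tau=\rho^2/\nu,
\]
so that $\|\theta^u\|\approx1/\tau$.

\begin{lemma}\label{sizes}
Generators never leave $U$, and some compact set $\sK\subset\sG$ meets every fiber of $\sB$. Moreover:
\begin{enumerate}
\item If a smooth function $F$ on $\sG$ restricts to a relative invariant of weight $\tau^k\rho^l$ on $\sB$, then $|F|\lesssim\tau^k\rho^l$ on $\sB$.
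\item The flow of $e_v$ from $\phi\in\sB$ is defined for $|v|\le\delta/\nu(\phi)$. Along it, $\log\tau$ and $\log\rho$ are uniformly Lipschitz functions of arclength.
\end{enumerate}
\end{lemma}
\begin{proof}
Every null direction is spanned by the vector $E_v$ of a frame in one fixed compact set. From such a frame, the flow of $e_v$ exists for $|v|\le\delta$, and $c_j$ stays bounded. If $E_v\in\ell$, then \eqref{pole} shows that the flow stays over $U$ and that $|\mu_0|\le1/\delta$. A bounded element of $\exp(\R\xi_v)$ then moves the frame into $\sB$, which gives $\sK$.

Each $\phi\in\sB$ is thus a frame in $\sK$ times an element of $B$ with diagonal part $\approx(\tau,\rho,\nu)$. Both (1) and (2) follow.
\end{proof}

In particular $|c|\lesssim\tau^j\rho^{3-j}$. For $\phi_k$ in a compact subset of $\sB$ and $f_k\in\Gamma$, we conclude that
\begin{equation}\label{contract}
\rho(f_k\phi_k)\to0\quad\Longrightarrow\quad\tau(f_k\phi_k)\to\infty,\quad\nu(f_k\phi_k)\to0.
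\end{equation}
Note that $\rho(f_k\phi_k)^3$ is comparable to the Jacobian of $f_k$.

\subsection{Some relative invariants}\label{invariants}
Put
\[
w=e_xe_vc_j,\qquad\Delta=6c_j\,e_x^2c_j-7(e_xc_j)^2.
\]
These are smooth functions on $\sG$, which we restrict to $\sB$. There $C(E_x,E_v,\cdot)=0$, so $[e_x,e_v]=0$.

The function $w$ measures the failure of $e_x$ to be tangent to $\sB$. It is a relative invariant, because $e_vc$ vanishes on $\sB$ and $\Ad(B)e_x\subset\R e_x+\R e_v+\mathfrak b$. It is constant along $e_v$, because $e_v^2c$ vanishes to second order on $\sB$ by \eqref{pole}.

On an open set where $w\equiv0$, the function $\Delta$ is also a relative invariant, constant along $e_v$. Indeed, $n$ and $\xi_u$ annihilate $e_xc$ and $e_x^2c$, while $\Upsilon=t\theta^x$ replaces these by $e_xc-3tc$ and $e_x^2c-7te_xc+\frac{21}2t^2c$. Along the flow of $e_x$, the function $\psi=|c|^{-1/6}$ satisfies
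\begin{equation}\label{psi}
\psi''=-\frac{\Delta}{36c^2}\,\psi.
\end{equation}
When $j=2$, the weights of $c$, $w$, $\Delta$ are $\tau^2\rho$, $\tau\rho^4$, $\tau^4\rho^4$.

Now suppose that $j=2$ and $w\equiv\Delta\equiv0$ on an open set. Over this set, the condition $e_xc=0$ defines a subbundle $\sA\subset\sB$ with structure algebra $\mathfrak q=\mathfrak a\oplus\langle n,\xi_u\rangle$. Both $e_x$ and $e_v$ are tangent to $\sA$. Put $\mathfrak s=\mathfrak q\oplus\langle e_x,e_v\rangle$. On $\sA$,
\[
\omega=\theta^u\,(e_u+m\bar n+m'\xi_v+a\xi_x)+\omega_{\mathfrak s}
\]
for some functions $m,m',a$ and an $\mathfrak s$-valued form $\omega_{\mathfrak s}$. The forms $\theta^u$ and $\omega_{\mathfrak s}$ give $\sA$ a volume form.

\begin{lemma}\label{J}
The time-$x$ flow of $e_x$ on $\sA$ has Jacobian $\Theta(x)$, a polynomial of degree at most two with $\Theta(0)=1$. On each member of a family of open sets with dense union, there is a nowhere zero relative invariant $J$ on $\sA$ with the following properties.
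\begin{enumerate}
\item $J$ is constant along $e_v$, and its weight is not a power of $\tau^2\rho$.
\item Along the flow of $e_x$, the function $J$ is either affine and non-constant, or equal to $\pm\Theta'/\Theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The only non-zero curvature term is the value $\pm c\xi_u\in\mathfrak s$ on $(e_u,e_x)$. So, modulo $\mathfrak s$, the flows of $e_x$ and $e_v$ act on tangent vectors by $\exp(-x\ad e_x)$ and $\exp(-v\ad e_v)$, and they act unipotently on $\mathfrak s$. Modulo $\mathfrak s$, the map $\ad e_v$ kills $e_u,\bar n,\xi_v,\xi_x$. The map $\ad e_x$ kills $\xi_x$ and, up to signs, sends $\xi_v\mapsto\bar n\mapsto e_u\mapsto0$. This gives the claim about $\Theta$. It also shows that $m,m',a$ are constant along $e_v$, and that $m=\pm\Theta'/\Theta$ along $e_x$.

Where $m\ne0$, take $J=m$, a relative invariant of weight $\rho$.

Where $m\equiv0$, also $m'\equiv0$, and $a$ is a relative invariant of weight $\tau\rho$ that is constant along $e_x$. The field $E=e_u+a\xi_x$ is tangent to $\sA$, and
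\[
\begin{gathered}
{[e_x,E]}=a[e_x,\xi_x]\pm c\xi_u,\qquad[e_v,E]=\pm an,\\
[n,E]=\pm e_x\pm a\xi_u,\qquad[\xi_u,E]=[\xi_u,e_u].
\end{gathered}
\]
If $a\neq0$, take $J=5Ea/a-3Ec/c$, of weight $\tau$. If $a\equiv0$, take $J=5cE^2c-6(Ec)^2$, of weight $\tau^6\rho^2$. These brackets and \eqref{coroots} show that $J$ is annihilated by $n$, $\xi_u$ and $e_v$. They also give $e_xJ=\pm(10-9)a$ in the first case, and $e_xJ=\pm25c^3$ in the second. In particular, $J\ne0$ on a dense set.
\end{proof}

The proof also shows that the conditions $m\equiv0$ and $m\equiv a\equiv0$ propagate along the flows of $e_x$ and $e_v$. So the formula chosen for $J$ remains valid along these flows.

\subsection{Framed and isotropic pieces}

\begin{proposition}\label{pieces}
A dense open subset of $U$ is a union of open sets of the following two kinds.
\begin{enumerate}
\item \emph{Framed pieces}, which carry a natural conformal basis $(E_u,E_x,E_v)$ with $E_v\in\ell$ and $c=\pm1$. This basis is obtained from the curvature jets by rational operations and by taking powers of $|c|$ and of $|F_0|$, for one further relative invariant $F_0$.
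\item \emph{Isotropic pieces}, where $j=2$ and a natural metric $h$ and section $X$ of $\ell$ satisfy \eqref{homog} with $Z=X$, $b\neq0$ and $\lambda_1=-b^2/2$. Here $c=\pm1$ in $h$-normalized frames with $E_v=X$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $j=1$, the conditions $c_2=e_xc_1=e_uc_1=0$ reduce $\sB$ to the diagonal group, and so define a natural Weyl connection. Since $C=d^\nabla\sP$, some component $F_0$ of its Schouten tensor is non-zero on a dense open set. The weight of $F_0$ is a product of two of $\tau,\rho,\rho^2/\tau$, which is never a power of $\tau\rho^2$. Setting $|c|=|F_0|=1$ gives a framed piece.

If $j=2$, then near each point of a dense open set one of $w,\Delta,J$ is a non-zero relative invariant $F_0$. Setting $|c|=|F_0|=1$ defines a natural metric $h$ and null field $X=E_v$. The components of $\nabla X$, of $\sP$, and of their first two covariant derivatives are polynomials in the parameter of the remaining null rotation. If one of them has constant positive degree on an open set, we fix that parameter by killing its second-highest coefficient. This gives a framed piece.

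Otherwise all these tensors are invariant under null rotations. Writing $\theta=X^\flat$, this means that
\[
\nabla_AX=b\,A\times X+k\,\theta(A)X,\qquad\sP=\lambda_1h+\lambda_2\theta\otimes\theta.
\]
It also means that each function $F\in\{b,k,\lambda_1,\lambda_2\}$ has $dF=F'\theta$ with $dF'\wedge\theta=0$. As $d\theta=\pm2b*\theta$, the identity $ddF=0$ gives $bF'=0$.

If $b\equiv0$ on an open set, then $R(\cdot,\cdot)X=0$ there. So $\lambda_1=0$ and $C=0$, which is false. Hence $b,k,\lambda_1,\lambda_2$ are locally constant and $b\ne0$. Differentiating $\nabla X$ now gives
\[
R(A,A')X=-b^2\bigl(\theta(A')A-\theta(A)A'\bigr)+k\,d\theta(A,A')X.
\]
The form of $\sP$ gives instead $R(A,A')X=2\lambda_1(\theta(A')A-\theta(A)A')$. Therefore $k=0$ and $\lambda_1=-b^2/2$.
\end{proof}

Isotropic pieces resemble anti-de Sitter space along their leaves, and so will some framed pieces.

\begin{definition}
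An open subset of $U$ is \emph{AdS-like} if it carries a metric $h\in[g]$, a section $X$ of $\ell$ and a constant $b\neq0$ such that $c$ is constant in $h$-normalized frames with $E_v=X$, and such that in these frames
\[
\nabla_AX=b\,\theta^x(A)X,\qquad\sP(A,A')=-\tfrac12b^2h(A,A')\qquad(A,A'\in\ell^\perp).
\]
\end{definition}

\begin{lemma}\label{ads}
On an AdS-like set, $w=0$. Along the flow of $e_x$ in $\sB$, the function $\sigma=h(E_x,E_x)^{-1/2}$ satisfies
\[
\sigma'^2-2\sigma\sigma''=b^2,\qquad\Delta=(9-j^2)\,b^2c^2/\sigma^2.
\]
\end{lemma}
\begin{proof}
The Levi-Civita frames of $h$ with $E_v\in\ell$ lie in $\sB$, and $\sP(E_x,E_v)=0$. So $e_x$ is tangent to $\sB$, and $w=0$.

The transformation law of $\sP$ gives $\sigma\sigma''-\frac12\sigma'^2=-\frac12b^2$. Along the flow, $\sigma E_v$ is parallel for $h$, so it is a constant multiple of $\exp(\pm b\int dx/\sigma)X$. Hence $\psi=|c|^{-1/6}$ is a constant multiple of $\sigma^{1/2}\exp(\pm\frac{jb}6\int dx/\sigma)$. This yields $\psi''=(\frac{j^2}{36}-\frac14)b^2\psi/\sigma^2$, and \eqref{psi} finishes the proof.
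\end{proof}

\section{Generators through a framed piece}
Throughout this section, $W$ is a framed piece. By Lemma \ref{collapse}, there is a sequence $f_k\to\infty$ whose Jacobians tend to $0$ almost everywhere on $W$. We call the points where this happens \emph{good}. By \eqref{contract} and Lemma \ref{sizes}(2), the generator through a good point is complete.

\begin{definition}
An \emph{escaping set} is a subset $D_0$ of positive measure in a disk transverse to $\ell$, such that the generators through $D_0$ are complete and the unit-speed flow along $\ell$ is injective on $D_0\times[0,\infty)$.
\end{definition}

Our goal is the following.

\begin{proposition}\label{dichotomy}
Every non-empty open subset of $W$ either contains an AdS-like open set or meets all the generators of some escaping set.
\end{proposition}

\subsection{Contracted curves}

\begin{lemma}\label{curves}
Let $y$ be a good point in a fixed compact subset of $W$, and let $\varepsilon>0$ be small. After passing to a subsequence, there are frames $\phi_k\to\phi_\infty$, lying in a compact set independent of $y$, and paths of length $O(\sqrt\varepsilon)$ from $y$ to their base points, with the following properties.
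\begin{enumerate}
\item Along these paths, and along the flow lines of $e_x$ through $\phi_k$ for $|x|\le\varepsilon'$, the Jacobians of $f_k$ tend uniformly to $0$. The images of these curves under $f_k$ have lengths tending to $0$. Here $\varepsilon'>0$ is independent of $y$.
\item The frame $\phi_\infty$ lies in $\sB$. Along its flow line of $e_v$, each curvature jet is a polynomial whose degree is bounded in terms of the order of the jet.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a frame $\phi$ over $y$ and write $f_k\phi=\phi'_kp_k$ with $\phi_k'$ bounded. We drop the index $k$. Use the form $2z_1z_5+2z_2z_4+z_3^2$ on $\R^{2,3}$, and take a Cartan decomposition
\[
p=\kappa\,d\,\kappa',\qquad d=\diag(\lambda,\lambda',1,1/\lambda',1/\lambda),\qquad\lambda\ge\lambda'\ge1.
\]
Let $z=(z',z_3,z'')\in\R^2\times\R\times\R^2$ be the unit vector on the ray $\kappa'o$. The conformal factor of $p$ at $o$ is $1/|dz|$, so $|dz|\to\infty$. The last three coordinates of $dz$ are bounded, so $|(dz)'|\to\infty$ and $\lambda\to\infty$.

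If $|z'|<\varepsilon$, move $[z]$ by $\diag(s,s,1,1/s,1/s)$, with $s\geq1$, until its unit representative has $|z'|=\varepsilon$. Since $z_3^2\le2|z'||z''|$, this path has length $O(\sqrt\varepsilon)$. These matrices commute with $d$. Therefore the image of the path under $d$ has length $O(1/|dz|)$, and the conformal factor along the path is $O(1/|dz|)$. By \eqref{dev}, we obtain the first path in (1). We may now assume that $|z'|\ge\varepsilon$.

Let $\mathfrak h$ be the Heisenberg algebra that is the nilradical of the stabilizer of the null plane $\{z'=0,\,z_3=0\}$. Its group preserves $z'$. The map $\Ad(d)$ is bounded on $\mathfrak h$ and multiplies its center by $1/(\lambda\lambda')$. As $|z'|\ge\varepsilon$, there is $\gamma$ in a compact subset of $G$ such that $\gamma o=[z]$, $\Ad(\gamma)e_x\in\mathfrak h$, and $\Ad(\gamma)e_v$ spans the center of $\mathfrak h$. Let $\phi_k$ be the frame at the end of the first path that corresponds to $\kappa'^{-1}\gamma$.

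For $Z=e_x$ or $e_v$, and $t$ bounded, the vector $d\exp(t\Ad(\gamma)Z)z$ has constant, large first two coordinates. Its other coordinates are bounded, with bounded derivatives. By \eqref{dev}, this proves (1), and shows that $Df_k$ sends the vectors $E_x,E_v$ of $\phi_k$ to vectors tending to $0$. As $C$ is invariant, $c_{-2}=c_{-1}=0$ at $\phi_\infty$. Since $Y$ is nilpotent, it follows that $E_v\in\ell$.

Finally, $f_k\phi_k$ is a bounded frame times an element $p'\in P$ with $\|p'\|\lesssim\lambda$ and $\Ad(p')e_v=O(1/\lambda)$. The curvature jets of a given order are the components of a $\Gamma$-invariant equivariant map to a finite-dimensional $P$-module, on which $p'^{\pm1}$ acts with norm $O(\lambda^N)$ for some $N$. So their $(N+1)$-st derivatives along $e_v$ are $O(1/\lambda)$ on bounded segments of the flow line through $\phi_k$. In the limit, they are polynomials. In particular $c$ is a polynomial, so \eqref{pole} gives $\mu_0=0$, that is, $\phi_\infty\in\sB$.
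\end{proof}

The base points of the frames $\phi_\infty$ are dense in $W$. Changing the initial frame by an element of $B$ changes a flow line of $e_v$ polynomially in $v$. By continuity, we obtain:
\begin{equation}\label{poly}
\parbox{0.8\textwidth}{\emph{The curvature jets are polynomials in $v$ along every flow line of $e_v$ in $\sB$ that passes over $W$.}}
\end{equation}

\subsection{A trichotomy}

\begin{lemma}\label{trichotomy}
Every non-empty open subset of $W$ either satisfies the conclusion of Proposition \ref{dichotomy}, or contains an open set with the following property: $j=2$, and a section $X$ of $\ell$ commutes with the natural basis, both on this set and along the generators through it.
\end{lemma}
\begin{proof}
Consider the relative invariants on $\sB|_W$ that are rational functions of the curvature jets. Suppose that one of them, $F$, has $e_vF\ne0$ on an open set $W'$. By \eqref{poly}, $F$ is a non-constant rational function of $v$ along each generator through $W'$. It is well defined up to a constant factor and an affine change of $v$. The barycenter of its complex zeros and poles therefore marks exactly one point on each complete generator through $W'$.

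Such a generator is not closed, since its period would act as a fixed-point-free affine map preserving the mark. The marks depend measurably on the generator. Choose a flow box containing the marks of a set of generators of positive measure, and slide those marks to a transverse disk. This gives an escaping set.

So suppose that all these relative invariants are constant along $e_v$. Then the normalizations that define the natural basis remain valid along the generators, and $E_v$ is a constant multiple of $\partial_v$ on each of them. The structure functions of the basis and all their iterated derivatives, which we call \emph{scalars}, are constant along generators. We have
\[
\begin{gathered}
{[E_v,E_x]}=pE_v,\qquad[E_v,E_u]=rE_x+sE_v,\\
[E_x,E_u]=qE_u+q'E_x+q''E_v,
\end{gathered}
\]
and the Jacobi identity says that
\begin{equation}\label{jacobi}
qr=pr+E_xr,\qquad qs+q'p=E_xs-E_up.
\end{equation}

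\emph{Case 1: $r\ne0$ on an open set.} For every scalar $F$ we have $rE_xF=[E_v,E_u]F=0$, so $E_xF=0$ and $q=p$. Let $h$ be the natural metric. The scalars $p,q,r$ have boost weight zero, while $s,q',q''$ and derivatives along $E_u$ have positive boost weight. So curvature components of boost weight at most zero can be computed as if $s=q'=q''=0$ and $p,r$ were constant. In that model, Koszul's formula gives
\[
\nabla_{E_x}E_v=-(p+\tfrac r2)E_v,\qquad\mathrm{Ric}=(\tfrac12r^2+rp)h-r(r+p)\,\theta^x\otimes\theta^x.
\]
Hence $c_0=\pm r^2(r+p)$. As $c_0=0$, we get $q=p=-r$. Then $qE_uF=[E_x,E_u]F=0$ for every scalar, so $r$ is constant. The displayed formulas now show that the set is AdS-like, with $X=E_v$ and $b=r/2$.

\emph{Case 2: $r\equiv0$ on an open set.} By \eqref{jacobi}, the form $p\theta^x+s\theta^u$ is closed. Write it locally as $d\log\lambda$. Then $X=\lambda E_v$ commutes with the basis.

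Since $\ell^\perp$ is integrable, we can rescale $h$ by an $X$-invariant function to make $X^\flat$ closed. Then $X$ is parallel, so in suitable coordinates $X=\partial_v$ and the metric is
\begin{equation}\label{pp}
dx^2-2\,du\,dv+H(u,x)\,du^2.
\end{equation}
Its Cotton--York tensor is a multiple of $du^2$, so $j=2$.
\end{proof}

\subsection{Completeness}
It remains to treat Case 2. Let $D$ be a small rectangle in the $(u,x)$-plane, and give $D\times\R$ the metric \eqref{pp}, with $\partial_v$ future-directed. Let $\Omega\subset D\times\R$ be the open set of pairs $(z,v)$ for which the flow of $X$ from $(z,0)$ exists for time $v$. The flow defines a conformal local diffeomorphism $\Phi:\Omega\to U$. We know that almost all generators are complete, but we need an open set of them.

\begin{lemma}\label{complete}
After shrinking $D$ to a suitable subrectangle, $\Omega=D\times\R$.
\end{lemma}
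\begin{proof}
\emph{Step 1: walls.} Apply Lemma \ref{curves} at a good point $y$, with $\varepsilon$ fixed. Along the curves in that lemma, $\tau\to\infty$ and $\nu\to0$ by \eqref{contract}. Since $\|Df_kA\|\gtrsim\tau|\theta^u(A)|$ and the images are short, the oscillation of $u$ on these curves tends to $0$. The flow lines of $e_x$ converge to a curve transverse to $\ell$, of length bounded below.

Their projections to $D$ are therefore graphs $u=\gamma_k(x)$ over an interval of length bounded below, and they converge to the line $u=u(y)$. As $\nu\to0$, each compact subset of $\{u=\gamma_k(x)\}\times\R$ with $|v|\le V$ lies in $\Omega$ once $k$ is large in terms of $V$.

The values $u(y)$ are dense. Choose finitely many short $x$-intervals, so that each of the intervals above contains one of them. One of these occurs for a set of values $u(y)$ that is dense in some interval. After shrinking $D$, we thus have the following: for any $u_0$, $V$ and $\eta>0$, there is a graph $u=\gamma(x)$ across $D$, with $u_0-\eta<\gamma<u_0$, over which $\Omega$ contains all points with $|v|\le V+1$. The same is true with $u_0<\gamma<u_0+\eta$.

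\emph{Step 2: a first singular point.} Fix $z_0=(u_0,x_0)$ in the interior of $D$, and $V>0$. We show that $(z_0,V)\in\Omega$. Negative times are handled in the same way, using the other wall.

Choose $\Lambda>\sup|H|$. The closed future cone $\mathcal C$ of the flat metric $dx^2-2\,du\,dv-\Lambda\,du^2$ contains all future causal vectors of \eqref{pp}. The function $t=v+\Lambda u$ is positive on $\mathcal C\setminus\{0\}$. Put
\[
Z=\bigl((z_0,V)-\mathcal C\bigr)\cap\{u\ge\gamma(x),\ v\ge0\}.
\]
On $Z$ we have $(x-x_0)^2\le2\eta V+\Lambda\eta^2$ and $v\le V+\Lambda\eta$. So, for small $\eta$, the set $Z$ is compact and lies over the interior of $D$.

Suppose that $Z\not\subset\Omega$, and let $z$ minimize $t$ on $Z\setminus\Omega$. Then $z$ lies neither on the wall nor on $\{v=0\}$. Hence, near $z$, all of $(z-\mathcal C)\setminus\{z\}$ lies in $\Omega$. The generator approaching $z$ from the past has infinite length in $M$, since otherwise $z\in\Omega$. So there are points $z_i\to z$ on it with $\|\Phi_*\partial_v\|\to\infty$. We may assume that $y_i=\Phi(z_i)$ converges to some $y_\infty$.

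Fix a small $\epsilon>0$. A past causal curve from $y_i$ of length at most $1$ lifts from $z_i$, within $z_i-\mathcal C$, at least until it reaches the set
\[
(z-\mathcal C)\cap\{t=t(z)-\epsilon\}.
\]
This set is compact in $\Omega$, so the $2$-jet of $\Phi_*\partial_v$ is bounded on it. That jet satisfies a linear differential equation along the curve. So if the lift reached this set, $\|\Phi_*\partial_v\|$ would be bounded at $z_i$ independently of $i$. For large $i$, therefore, the entire lift stays in $\{t>t(z)-\epsilon\}$.

Take a small open set $O$ in the chronological past of $y_\infty$. Lifting the geodesics from $y_i$ to $O$ gives conformal right inverses $\Psi_i:O\to\Omega$ of $\Phi$, which converge uniformly to the point $z$. On a null geodesic in $O$, with respect to projective parameters, $\Psi_i$ is a M\"obius map of a fixed interval into a shrinking interval. Its derivative thus tends to $0$ at interior points. Null vectors span the tangent space, so $D\Psi_i\to0$. The Cotton tensor on $O$ is the pullback by $\Psi_i$ of the bounded Cotton tensor of \eqref{pp}, so it vanishes. But $O\subset\Phi(\Omega)\subset U$, a contradiction.
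\end{proof}

\subsection{Recurrence and helicity}
If, for some disk in $D$, the points whose generators never return to that disk in forward time have positive measure, then these points form an escaping set. Otherwise almost every generator through $D$ is forward recurrent. So the following lemma completes the proof of Proposition \ref{dichotomy}.

\begin{lemma}\label{helicity}
No generator through the interior of $D$ is forward recurrent.
\end{lemma}
\begin{proof}
\emph{Step 1: invariant tori.} The natural basis pulls back under $\Phi$ to a $\partial_v$-invariant basis on $D\times\R$, and $\theta^u,\theta^x$ descend to $D$. The flows of the basis exist for a uniform time over compact subsets of $D$. Consequently, whenever a generator joins two points near the center of $D$, the corresponding holonomy germ extends to a disk of uniform size, and it preserves $(\theta^u,\theta^x)$.

The holonomy pseudogroup is thus a complete pseudogroup of local isometries. By Salem's theorem \cite{Salem}, the closure of such a pseudogroup is a Lie pseudogroup, whose orbits are the closures of the original orbits. As ours preserves a coframe, the orbit closures in $D$ are parallel submanifolds of one dimension $d$, without holonomy.

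Suppose that the generator through $z_0$ is recurrent. Take a small closed ball about $z_0$, and let $S$ be the closure of the set of forward returns of $z_0$ to the interior of this ball. Each point of $S$ is close to such a return. Its generator stays transversally close to that of $z_0$ forever, so it comes back to the interior of the ball. By compactness of $S$, the return times are bounded. Hence the closure $\T$ of the generator is a compact submanifold of $\Phi(D\times\R)$, of dimension $d+1$. Note that $\Phi(D\times\R)$ is framed.

Because $j=2$, Lemma \ref{sizes}(1) gives
\begin{equation}\label{fivehalves}
\nu\lesssim\rho^{5/2}
\end{equation}
for the images of the natural frames under all $f\in\Gamma$. Also, $\int_K\rho^3\to0$ as $f\to\infty$, for each compact $K$ in a framed set.

If $d=2$, then $\T=M$, contradicting Lemma \ref{collapse}. If $d=0$, then a neighborhood of $\T$ is fibered by closed generators. By \eqref{fivehalves}, the average length of their images tends to $0$. This is impossible, as closed causal curves in $M$ have length bounded below.

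So $d=1$. A neighborhood of $\T$ is then a product of tori $\T_y$, indexed by the signed transverse distance $y$ from $\T$, and the generators are dense in each $\T_y$. Let $\chi\ge0$ be a non-zero bump function, and put
\[
\beta=\chi(y)\,\theta^u\wedge\theta^x=\chi(y)\,dy\wedge\eta.
\]
Here $\eta$ is the transverse unit form orthogonal to $dy$. The form $\beta$ is closed. The restriction of $\eta$ to $\T_y$ is closed with dense leaves, so its class spans an irrational line $L\subset H^1(\T;\R)$. By continuity, $L$ does not depend on $y$.

At the image of a point, $\|f_*\beta\|\lesssim\nu/\rho^3\lesssim\rho^{-1/2}$ by \eqref{fivehalves}. By H\"older's inequality,
\begin{equation}\label{energy}
\int_M\|f_*\beta\|^{3/2}\lesssim\int_{\operatorname{supp}\beta}\rho^{9/4}\longrightarrow0\qquad(f\to\infty).
\end{equation}

\emph{Step 2: exactness.} The tori $f(\T_y)$ are minimal sets for the flow along $\ell$, so any two are equal or disjoint. If $\T$ separates $M$, put $\hat M=M$ and $t=\mathrm{id}$.

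Suppose that $\T$ does not separate. Disjoint connected surfaces in $M$ represent only finitely many homology classes, since their dual graphs have first Betti number at most $b_1(M)$. After passing to a finite-index subgroup, we may assume that $\Gamma$ fixes the class of $\T$. Let $\hat M$ be the infinite cyclic cover dual to this class, with deck generator $t$.

In both cases, we lift $\T$ and $\beta$ to $\hat M$, where $\T$ separates. Each $f\in\Gamma$ has a lift $\hat f$ commuting with $t$. Since the translated tori do not cross the lifts of $\T$, we can choose $\hat f$ so that all the forms $\hat f_*\beta$ are supported in one compact set. Then $\hat f^{-1}\hat f'$ differs from the chosen lift of $f^{-1}f'$ by a bounded power of $t$.

The classes $[\hat f_*\beta]\in H^2_c(\hat M;\R)$ span a finite-dimensional space. They tend to $0$ by \eqref{energy}, so they are bounded. It follows that the maps $\hat f^{-1}_*$ are uniformly bounded on a spanning set, hence on this space. Therefore $[\beta]=\hat f_*^{-1}[\hat f_*\beta]$ is $0$. Write $\beta=d\alpha$ with $\alpha$ compactly supported.

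\emph{Step 3: helicity.} The number $\mathcal H=\int\alpha\wedge\beta$ is independent of $\alpha$, and is unchanged when $\beta$ is replaced by $\hat f_*\beta$. By finite-dimensionality, all the $\hat f_*\beta$ have primitives supported in one compact submanifold with boundary. On its double, Hodge theory and the Sobolev inequality give primitives with $L^3$ norm $\lesssim\|\hat f_*\beta\|_{L^{3/2}}$. So $|\mathcal H|\lesssim\|\hat f_*\beta\|_{L^{3/2}}^2$, and \eqref{energy} gives $\mathcal H=0$.

On the other hand, $\alpha$ is closed on each $\T_y$, and on both sides of the support of $\beta$. Let $\alpha_\pm\in H^1(\T;\R)$ be its classes on the two sides. The compactly supported classes on either side restrict to a rational subspace of $H^1(\T;\R)$. This subspace is isotropic by Stokes' theorem, so it has dimension at most one. Thus each $\alpha_\pm$ is a real multiple of a rational class.

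The difference $\alpha_+-\alpha_-$ is a non-zero element of the irrational line $L$. Hence $\alpha_-\notin L$. The class of $\alpha$ on $\T_y$ lies in $\alpha_-+L$, so $\int_{\T_y}\alpha\wedge\eta$ is non-zero and of constant sign. Integrating against $\chi(y)\,dy$ gives $\mathcal H\ne0$, a contradiction.
\end{proof}

\section{The global argument}
By Propositions \ref{pieces} and \ref{dichotomy}, every non-empty open subset of $U$ contains an AdS-like set or meets all the generators of an escaping set. We now let the compactness of $M$ decide between these two possibilities.

\subsection{Curvature along escaping generators}

\begin{lemma}\label{escape}
If there is an escaping set $D_0$, then $j=2$. Along almost every generator through $D_0$, we have $w=0$, and $\tau\to\infty$ in forward time along the flow of $e_v$. If $w\equiv0$ on $U$, then also $\Delta=0$ on these generators.
\end{lemma}
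\begin{proof}
Choose frames in $\sB$ over the disk, and let them flow along $e_v$. Since $\theta^u\wedge\theta^x$ is preserved, the tube of generators has volume element $\approx\tau\rho\,ds\,dz$, where $s$ is arclength and $z\in D_0$. The tube is embedded, so $\int\tau\rho\,ds<\infty$ for almost every $z$. By Lemma \ref{sizes}(2), $\tau\rho\to0$.

Completeness says that $\int\tau\rho^{-2}ds=\int dv=\infty$. So $\rho\to0$ along some sequence of times. The functions $c$ and $w$ are constant along the flow. If $j=1$, then $|c|\lesssim\tau\rho^2$ gives $c=0$, which is false. So $j=2$, and $|c|\lesssim\tau\cdot\tau\rho$ gives $\tau\to\infty$. Finally, $|w|\lesssim\tau\rho^4$ and, when $w\equiv0$, $|\Delta|\lesssim(\tau\rho)^4$.
\end{proof}

Together with Lemma \ref{ads}, this shows that $w$ vanishes on a dense set. So $w\equiv0$, and $\Delta$ is a relative invariant on all of $U$. Put $V=\{\Delta\ne0\}\subset U$. By Lemmas \ref{ads} and \ref{escape}, the AdS-like sets are contained in $V$ and are dense in it.

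\subsection{The homogeneous case}

\begin{proposition}\label{Vcase}
If $V\neq\emptyset$, then the conclusion of Theorem \ref{main} holds.
\end{proposition}
\begin{proof}
By Lemma \ref{ads}, $\Delta>0$ on $V$. Define a natural metric $h$ on $V$ by
\[
h(E_x,E_x)=\sigma^{-2}=\frac{\Delta}{(9-j^2)c^2}.
\]
By density, the equations of Lemma \ref{ads} hold throughout $V$ with $b^2=1$.

Follow the flow of $e_x$ from a frame in $\sK\cap\sB$ over $V$. It exists for $|x|\le\delta$, and $c$ stays bounded. While the flow remains over $V$, the function $\sigma$ is a polynomial of degree at most two with discriminant $1$. So it has a root $x_1$ with $|x_1|\le2\sigma(0)$, which we take to be the root nearest to $0$. Also
\[
\psi''=-\frac{9-j^2}{36\sigma^2}\,\psi,\qquad\psi=|c|^{-1/6}.
\]
This linear equation keeps $c$ and $\Delta$ non-zero, so the flow cannot leave $V$ before $x_1$. Its exponents at $x_1$ are $\frac12\pm\frac j6>0$, so $|c|\to\infty$ at $x_1$. Therefore $2\sigma(0)\ge\delta$, and $\vol_h\lesssim\vol$.

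By Lemma \ref{collapse}, $V$ contains no framed piece. So $j=2$ and the isotropic pieces are dense in $V$. Normalize $X\in\ell$ by $c=\pm1$. By density, $(h,X)$ satisfies \eqref{homog} on $V$, with locally constant coefficients. It remains to prove that $V=M$.

Write $h=\varsigma^{-2}g$, and let $\gamma:[0,1]\to M$ be a null geodesic of $g$ with $\gamma([0,1))\subset V$. If $\gamma$ is a generator, then $\gamma(1)\in V$, because $c$ and $\Delta$ are constant along $e_v$. Otherwise $E=g(X,\dot\gamma)$ is a non-zero constant, since $X$ is conformal. With $k=\sP^g(\dot\gamma,\dot\gamma)$, the transformation law of $\sP$ gives
\[
\ddot\varsigma+k\varsigma=\lambda_2E^2\varsigma^{-3}.
\]
It follows that $F=\varsigma^2$ satisfies the linear equation $\dddot F+4k\dot F+2\dot kF=0$. So $\varsigma$ is bounded.

Now $\|C\|\approx\|X\|^2\varsigma^{-5}\gtrsim E^2\varsigma^{-5}$, so $\gamma(1)\in U$. In frames from $\sK$, the function $\Delta/c^2\approx\varsigma^{-2}$ stays away from $0$, so $\gamma(1)\in V$. Any two points of $M$ are joined by a broken null geodesic, and thus $V=M$.
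\end{proof}

\subsection{The remaining case}

\begin{proposition}\label{noV}
The set $V$ is not empty.
\end{proposition}
\begin{proof}
Suppose that $\Delta\equiv0$. Then there are no AdS-like sets, so every non-empty open subset of $U$ meets all the generators of some escaping set. In particular $j=2$, and the bundle $\sA$ is defined over all of $U$.

By \eqref{psi}, the function $|c|^{-1/6}$ is affine along the flow of $e_x$. Starting from $\sK\cap\sB$, this flow therefore stays over $U$ for $|x|\le\delta$. Since $c$ stays bounded, $|e_xc|\lesssim|c|$ at the starting frame. So some compact set $\sK'\subset\sG$ meets each fiber of $\sA$ in a set of measure $\approx1$. Any compact subset of $\sG$ meets $\sA$ in a set of finite volume.

Choose an escaping set $D_0$ whose generators all meet one of the open sets of Lemma \ref{J}. Choose frames $\phi_z\in\sA$ over $z\in D_0$, with $c=\pm1$. Along the flow of $e_x$ from $\phi_z$, the invariant $J$ is given by a rational function $J_z(x)$ that tends to $0$ or $\infty$ as $|x|\to\infty$. Shrink $D_0$, keeping positive measure, so that this convergence is uniform, $|J_z(0)|\approx1$, the frames $\phi_z$ are bounded, and Lemma \ref{escape} applies to every $z$.

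Fix a large number $T$. On the forward flow line of $e_v$ from each $\phi_z$, take the first point where $\tau=T$, and the segment of unit length that follows it. On this segment $\tau\approx T$. Let $\sE$ be the set of frames in $\sA\cap\sK'$ lying over these segments. Define
\[
R=\frac1{T^2|c|}
\]
on $\sA$. This function is constant along $e_x$.

A frame $\phi\in\sE$ differs from the corresponding frame on the flow line from $\phi_z$ by an element with diagonal part $\approx(T,\rho)$. Comparing values of $c$ gives $\rho\approx R(\phi)$. The tube is embedded, with volume element $\approx\tau\rho\,ds\,dz$, so
\begin{equation}\label{lower}
\int_{\sE}R^{-1}\approx T\,|D_0|.
\end{equation}

We claim that a segment of length $\delta$ in a flow line of $e_x$ spends time $\lesssim R$ in $\sE$. Let $\tau^k\rho^l$ be the weight of $J$. Then $|J|\,T^kR^l\approx1$ on $\sE$. Suppose that both $\phi$ and its time-$x$ image $\phi(x)$ lie in $\sE$. Then $|J(\phi(x))|\approx|J(\phi)|$. On the other hand, $e_x$ and $e_v$ commute and $J$ is constant along $e_v$, so
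\[
\frac{J(\phi(x))}{J(\phi)}=\frac{J_z(x/\rho')}{J_z(0)}\qquad\text{for some }\rho'\approx R(\phi).
\]
This forces $|x|\lesssim R$, which proves the claim.

Now push the measure $R^{-1}d\phi$ on $\sE$ along the flow of $e_x$, and integrate over $0\le x\le\delta$. The images lie in a fixed compact subset of $\sG$. By Lemma \ref{J}, Fubini's theorem and the claim,
\[
\int_{\sE}R^{-1}\int_0^\delta|\Theta(x)|\,dx\,d\phi\lesssim1.
\]
A polynomial of degree at most two with $\Theta(0)=1$ has $\int_0^\delta|\Theta|\gtrsim1$. So $\int_{\sE}R^{-1}\lesssim1$, uniformly in $T$. This contradicts \eqref{lower} when $T$ is large.
\end{proof}

Propositions \ref{nonnil}, \ref{Vcase} and \ref{noV} together prove Theorem \ref{main}, and with it Theorem \ref{llc}.

\section{Applications}
Theorem \ref{main} turns questions about conformal groups of non-flat three-manifolds into questions about isometry groups, which Frances has answered. By \cite[Theorems A and C]{Fr20}, a closed, oriented, time-oriented smooth Lorentzian three-manifold with non-compact isometry group is homeomorphic to a torus bundle or to a quotient of $\widetilde{\mathrm{SL}}_2\R$ by a uniform lattice. If it is locally homogeneous and not flat, then it is modelled on a left-invariant metric on $\widetilde{\mathrm{SL}}_2\R$ or on the Lorentz--Heisenberg metric.

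\begin{corollary}\label{class}
A closed connected smooth Lorentzian three-manifold with non-compact conformal group is either conformally flat, or conformal to a metric modelled on a left-invariant metric on $\widetilde{\mathrm{SL}}_2\R$ or on the Heisenberg group.
\end{corollary}

Both non-flat families occur \cite[Section 2]{Fr20}. Next, we remove the analyticity hypothesis from the theorem of Melnick and Pecastaing \cite{MP} in dimension three.

\begin{corollary}
A closed connected smooth Lorentzian three-manifold with finite fundamental group has compact conformal group.
\end{corollary}
\begin{proof}
The manifold is not conformally flat. Otherwise its compact universal cover would map by a local diffeomorphism to the non-compact universal cover of the Einstein universe. If the conformal group were non-compact, Theorem \ref{main} and Frances's classification would make the fundamental group infinite.
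\end{proof}

Finally, we return to higher-order fixed points. The sprawl of \cite{Erickson} is the universal geometry carrying an automorphism with prescribed local behavior. For non-flat three-dimensional Lorentzian germs with a higher-order fixed point, none of the geometries to which it maps equivariantly is closed.

\begin{corollary}
Let $\alpha$ be a non-trivial conformal transformation of a connected Lorentzian three-manifold, with $\alpha(y)=y$ and $D_y\alpha=\mathrm{id}$. Let $O$ be a connected neighborhood of $y$ that is not conformally flat. Then $O$ has no conformal embedding into a closed Lorentzian three-manifold under which the germ of $\alpha$ at $y$ extends to a global conformal transformation.
\end{corollary}
\begin{proof}
An isometry of a connected manifold is determined by its $1$-jet at a point. So the extension would be essential, and Theorem \ref{llc} would make $O$ conformally flat.
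\end{proof}

\begin{thebibliography}{99}

\bibitem{Arnold} V.~I. Arnold, \emph{The asymptotic Hopf invariant and its applications}, Selecta Math. Soviet. \textbf{5} (1986), 327--345.

\bibitem{CS} A.~\v{C}ap and J.~Slov\'ak, \emph{Parabolic Geometries I}, Math. Surveys Monogr. 154, Amer. Math. Soc., 2009.

\bibitem{Carriere} Y.~Carri\`ere, \emph{Autour de la conjecture de L.~Markus sur les vari\'et\'es affines}, Invent. Math. \textbf{95} (1989), 615--628.

\bibitem{DG} G.~D'Ambra and M.~Gromov, \emph{Lectures on transformation groups: geometry and dynamics}, Surveys in Differential Geometry \textbf{1} (1991), 19--111.

\bibitem{DFMPZ} S.~Dumitrescu, C.~Frances, K.~Melnick, V.~Pecastaing and A.~Zeghib, \emph{A local Lorentzian Ferrand--Obata theorem for conformal vector fields}, arXiv:2511.03713.

\bibitem{Erickson} J.~W. Erickson, \emph{A method for determining Cartan geometries from the local behavior of automorphisms}, arXiv:2303.00561.

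\bibitem{Ferrand} J.~Lelong-Ferrand, \emph{Transformations conformes et quasi-conformes des vari\'et\'es riemanniennes compactes}, Acad. Roy. Belg. Cl. Sci. M\'em. \textbf{39} (1971), no.~5.

\bibitem{Fr05} C.~Frances, \emph{Sur les vari\'et\'es lorentziennes dont le groupe conforme est essentiel}, Math. Ann. \textbf{332} (2005), 103--119.

\bibitem{Fr07} C.~Frances, \emph{Causal conformal vector fields, and singularities of twistor spinors}, Ann. Global Anal. Geom. \textbf{32} (2007), 277--295.

\bibitem{Fr12} C.~Frances, \emph{D\'eg\'en\'erescence locale des transformations conformes pseudo-riemanniennes}, Ann. Inst. Fourier \textbf{62} (2012), 1627--1669.

\bibitem{Fr15} C.~Frances, \emph{About pseudo-Riemannian Lichnerowicz conjecture}, Transform. Groups \textbf{20} (2015), 1015--1022.

\bibitem{Fr20} C.~Frances, \emph{Lorentz dynamics on closed $3$-manifolds}, Ann. H. Lebesgue \textbf{3} (2020), 407--471.

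\bibitem{FM} C.~Frances and K.~Melnick, \emph{The Lorentzian Lichnerowicz conjecture for real-analytic, three-dimensional manifolds}, J. Reine Angew. Math. \textbf{803} (2023), 183--218.

\bibitem{FH} M.~H. Freedman and Z.-X. He, \emph{Divergence-free fields: energy and asymptotic crossing number}, Ann. of Math. \textbf{134} (1991), 189--229.

\bibitem{Kob} S.~Kobayashi, \emph{Transformation Groups in Differential Geometry}, Springer, 1972.

\bibitem{LMZ} T.~Leistner, L.~Mehidi and A.~Zeghib, \emph{Locally conformally homogeneous Lorentzian spaces}, arXiv:2602.02723.

\bibitem{Meh} L.~Mehidi, \emph{Conformal quotients of plane waves, and Lichnerowicz conjecture in a locally homogeneous setting}, arXiv:2503.08614.

\bibitem{MP} K.~Melnick and V.~Pecastaing, \emph{The conformal group of a compact simply connected Lorentzian manifold}, J. Amer. Math. Soc. \textbf{35} (2022), 81--122.

\bibitem{Obata} M.~Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. \textbf{6} (1971), 247--258.

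\bibitem{Pec} V.~Pecastaing, \emph{Lorentzian manifolds with a conformal action of $\mathrm{SL}(2,\R)$}, Comment. Math. Helv. \textbf{93} (2018), 401--439.

\bibitem{Salem} \'E.~Salem, \emph{Riemannian foliations and pseudogroups of isometries}, Appendix D in P.~Molino, \emph{Riemannian Foliations}, Progr. Math. 73, Birkh\"auser, 1988.

\bibitem{Zeghib} A.~Zeghib, \emph{Isometry groups and geodesic foliations of Lorentz manifolds. Part I}, Geom. Funct. Anal. \textbf{9} (1999), 775--822.

\end{thebibliography}

\end{document}
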